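# Low-degree polynomials simulate semidefinite programs on random instances

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose a semidefinite relaxation of size $N$ certifies a bound on a random instance with independent coordinates. We prove that a polynomial of degree $\tilde O(\log N)$ certifies the same bound, up to arbitrarily small noise. Low-degree lower bounds therefore imply lower bounds for sum-of-squares (SoS) and for every other semidefinite extended formulation. We deduce optimal $2^{\Omega(n)}$ size and $\Omega(n)$ SoS degree lower bounds for Max-Cut and independent set on random regular graphs, for the Sherrington–Kirkpatrick model, and for random constraint satisfaction problems. We also show that strong subsampling fails for SoS on Max-Cut, answering a question of Barak, Hardt, Holenstein and Steurer.

## 1. Introduction

Barak, Hardt, Holenstein and Steurer [BHHS] proposed studying average-case complexity by asking what strong semidefinite programs (SDPs) can certify about randomly sampled instances.

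The expected answer, which grew out of pseudo-calibration [BHK+, HKP+, Hop], is that SDPs are no stronger than low-degree polynomials. If a good solution can be planted without low-degree polynomials noticing, then SoS should fail to rule one out.

To our knowledge, no such general implication was known. Hopkins et al. [HKP+] converted SoS into spectral algorithms. Hsieh et al. [HKK+] derived from low-degree bounds the failure of some restricted tests. SoS lower bounds have been proved one family of problems at a time. We prove the implication for all SDP relaxations.

### 1.1 Definitions

An instance $G=(G_1,\dots,G_m)$ is drawn from a product measure $\nu=\bigotimes\nu_i$, where each $\nu_i$ has full support on a finite set. A function has *degree at most $k$* if it is a sum of functions of at most $k$ coordinates.

Write $F=\sum_S F_S$ for the Efron–Stein decomposition, $F^{=j}=\sum_{|S|=j}F_S$, and $T_zF=\sum_j z^jF^{=j}$. For $\rho\in[0,1]$, the operator $T_\rho$ averages over resampling each coordinate with probability $1-\rho$. If $f$ has degree one, as in all our applications, then $T_\rho f=\rho f+(1-\rho)\mathbb E f$. For matrices, $\|\cdot\|$ is the Frobenius norm and $\|F\|_q=(\mathbb E\|F(G)\|^q)^{1/q}$.

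Let $X$ be a finite set of solutions. An *SDP of size $N$* is a map $Q$ from $X$ to $N\times N$ positive semidefinite (PSD) matrices, chosen before the instance. It *certifies* $g\le s$ if
$$s-g(x)=\langle P,Q(x)\rangle\quad\text{for some }P\succeq0\text{ and all }x\in X.$$
Let $\mathrm{sdp}(g)$ be the least such $s$. This functional is subadditive.

By duality, this model covers every SDP relaxation whose feasible region does not depend on the instance [LRS]. Degree-$2D$ SoS is the case $Q(x)=v(x)v(x)^\top$, where $v$ lists the monomials of degree at most $D$. So on $n$ variables, a size bound $e^{\Omega(n)}$ implies a degree bound $\Omega(n)$.

Appending a diagonal block to $Q$ can only lower $\mathrm{sdp}$. We always append the constant $1$. In applications we also append constant-degree SoS, at cost $\mathrm{poly}(n)$.

### 1.2 The main theorem

**Theorem 1.** Fix $\rho\in(0,1)$ and $r\ge1$. Let $f(G,x)\in[-1,1]$ have degree at most $r$ in $G$. Suppose that an SDP of size $N$ certifies $f(G,\cdot)\le s(G)$ for every $G$, where $|s(G)|\le1$. Then for every $k\ge2$ there is a function $\Psi$ of degree at most $k$ such that
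$$\Psi(G)\ge\max_x T_\rho f(G,x)\ \text{ for every }G,\qquad \|\Psi-T_\rho s\|_2\le\delta .$$

**(a)** One can take $\delta=CN^2\exp(-ck/\log^2k)$, where $c,C>0$ depend only on $\rho$ and $r$.

**(b)** If all $\nu_i$ equal $\nu_1$ and $k\ge\alpha m$, one can take $\delta=CN^2e^{-cm}$, where $c,C>0$ depend only on $\rho,r,\alpha,\nu_1$.

For a planted distribution $\pi$ on instances, let $A_k=\|(d\pi/d\nu)^{\le k}\|_2$ be the usual low-degree norm. It is the maximum of $\mathbb E_\pi g/\|g\|_2$ over $g$ of degree at most $k$.

**Corollary 2.** Let $f$ and $\delta$ be as above, with $\mathrm{sdp}(f(G,\cdot))\le1$ for all $G$. Let $|s|\le 1$ and $\varepsilon>0$. If $\mathbb E_\pi\max_xT_\rho f(G,x)\ge s+\varepsilon$ and $A_k\delta\le\varepsilon/2$, then
$$\Pr_{G\sim\nu}\big[\mathrm{sdp}(f(G,\cdot))>s\big]\ge\big(\varepsilon/(4A_k)\big)^2 .$$

*Proof.* Apply Theorem 1 with $s(G)=\max\{s,\mathrm{sdp}(f(G,\cdot))\}$. Then
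$$\varepsilon\le\mathbb E_\pi[\Psi-s]\le A_k\|\Psi-s\|_2\le A_k\delta+2A_k\Pr[s(G)>s]^{1/2}.\qquad\square$$

In each application, concentration raises this probability to $1-o(1)$.

### 1.3 Applications

Below, $\varepsilon>0$ is arbitrary, $c>0$ depends on the fixed parameters, and "whp" means with probability $1-o(1)$.

**Random regular graphs.** A *$d$-regular template* is a nonnegative integer matrix $D$ with row sums $d$, together with a positive probability vector $\sigma$ satisfying $\sigma_aD_{ab}=\sigma_bD_{ba}$. It is *Ramanujan* if the eigenvalues of $D$ on $\sigma$-mean-zero functions have modulus at most $2\sqrt{d-1}$. Connected non-bipartite Ramanujan graphs are examples. For a symmetric payoff $\phi:[q]^2\to\mathbb R$, put
$$\mathrm{opt}_\phi(D)=\max_{\chi}\ \frac1d\sum_{a,b}\sigma_aD_{ab}\,\phi(\chi(a),\chi(b)).$$

**Theorem 3.** Fix $d\ge3$, a payoff $\phi$ and a Ramanujan template $D$. On a random $d$-regular graph with $n$ vertices, any SDP of size at most $e^{cn}$ whp gives the objective $\mathbb E_{uv\in E}\,\phi(x_u,x_v)$ value at least $\mathrm{opt}_\phi(D)-\varepsilon$.

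* *Max-Cut.* Let $\lambda\le2\sqrt{d-1}$ be the largest integer with the parity of $d$. The $2\times2$ template with off-diagonal entries $(d+\lambda)/2$ gives
$$\frac12+\frac{\lambda}{2d}>\frac12+\frac{\sqrt{d-1}-1}{d}.$$
The eigenvalue bound is $\frac12+\frac{\sqrt{d-1}}d$ [Fri]. It is therefore asymptotically optimal among all subexponential SDPs, and exactly optimal for $d=10,26,50,\dots$. The true value is about $\frac12+0.763/\sqrt d$ for large $d$ [DMS].

* *Independent set.* Use $\phi(x,y)=(x+y-dxy)/2$ on $\{0,1\}^2$, and the template with rows $(0,d)$ and $(\lambda,d-\lambda)$, where $\lambda=\lfloor2\sqrt{d-1}\rfloor$. This gives $\lambda/(d+\lambda)$, which is Hoffman's bound up to the rounding of $\lambda$. The substitution $x_u\mapsto x_u\prod_{v\sim u,\,v<u}(1-x_v)$ extends the result to SoS with the hard constraints $x_ux_v=0$.

For Max-Cut, the asymptotically sharp bound was known for SoS of degree 4 [MRX]. For independent set, Kothari, Potechin and Xu [KPX] obtained order $1/\sqrt d$ on $G(n,d/n)$, with a loss polynomial in the SoS degree. The bounds of Theorem 3 were predicted from hardness conjectures in [BBK+, KY], with supporting lower bounds for local-statistics SDPs of degree two in $x$.

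**The Sherrington–Kirkpatrick model.** Let $W$ be a GOE matrix with limiting spectrum $[-2,2]$, and let $X=\{\pm1\}^n$.

**Theorem 4.** Any SDP of size at most $e^{cn}$ has $\mathrm{sdp}(x^\top Wx/n)\ge2-\varepsilon$ whp.

The true maximum is about $1.526$. The previous bound was for SoS of degree $n^{\gamma}$, for a small $\gamma>0$ [GJJ+].

**Random constraint satisfaction.** Fix a Boolean predicate whose satisfying assignments support a $t$-wise uniform distribution, with $t\ge2$. Apply it to $m$ independent tuples of uniformly random literals on $n$ variables.

**Theorem 5.** The SDP value of the fraction of satisfied constraints is whp at least $1-\varepsilon$ in each of the following cases.

**(a)** $m=\Theta(n)$ and the size is at most $e^{cn}$.

**(b)** $n\le m\le n^{(t+1)/2-\Omega(1)}$ and the size is at most $\exp\big(cn(n/m)^{2/(t-1)}/\log^2n\big)$.

This trade-off was known for SoS [KMOW], and average-case bounds for general linear programs were proved in [BR]. For general SDPs the best bound was $\exp(\Omega(n/\log^2n))$, for worst-case instances, by Kothari and Lin [KL]. Part (a) improves it to the optimal order.

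**Subsampling.** The main open question of [BHHS] is whether strong SDPs for Max-Cut keep their value to within $\varepsilon$ when a $\Delta$-regular graph is restricted to a random $\mathrm{poly}(1/\varepsilon)/\Delta$ fraction of its vertices. They do not.

**Theorem 6.** There are simple regular graphs $H_n$, of degree $\Delta_n$, whose degree-10 SoS value for Max-Cut is at most $7/8+o(1)$ and which have the following property. For every constant $K\ge K_0(\varepsilon)$, the subgraph induced on a random $K/\Delta_n$ fraction of the vertices has expected SoS value at least $9/10-\varepsilon$, even at degree linear in its size.

### 1.4 Origins of the method, and its limits

Viewing the certificate as a function of the instance comes from [HKP+], and approximating PSD factors by low-degree squares comes from [LRS].

Kothari and Lin [KL, Lemma 3.3] proved that a noisy PSD-valued function on the uniform cube has a nearly low-degree factor. They applied it to the solution side $Q(x)$. We apply such a factorization to the instance side $P(G)$. Section 3 adapts their recursion to arbitrary product spaces and to the stronger norm we need.

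Section 4 removes the logarithms at linear degree by a different argument, whose gradual revealing of the instance is inspired by stochastic localization [Eld]. An exponential SDP bound for the matching polytope appears in [OAI]. We believe that proof also takes matrix square roots one coordinate at a time, and we claim no priority for that device. Our planted models come from [BKW, BBK+, KY].

Theorem 1 allows a small amount of noise, and it does not in general cover hard constraints that depend on the instance. It concerns SDPs only: the low-degree conjecture for arbitrary algorithms has counterexamples [Mao].

## 2. Reduction to positive approximation

**Theorem 7.** Fix $\rho\in(0,1)$. Let $P(G)$ be an $N\times N$ PSD matrix of trace at most 1. For every $k\ge 2$ there is a matrix function $U$ of degree at most $2k$, with $U(G)\succeq0$ for every $G$, such that:

**(a)** $\|T_\rho P-U\|_4\le CN\exp(-ck/\log^2k)$ in general;

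**(b)** $\|T_\rho P-U\|_4\le CNe^{-cm}$ under the assumptions of Theorem 1(b).

We prove this in Sections 3 and 4. First we need a way to truncate the degree that works without hypercontractivity.

**Lemma 8.** For each $R>1$ there are $c,C>0$ and linear operators $S_kB=\sum_{j\le k}a_{kj}B^{=j}$ with the following property. Suppose $\|B(G)\|\le1$ for all $G$, and put $M(G)=\max\{1,\sup_{|z|\le R}\|T_zB(G)\|\}$. Then
$$\|B(G)-S_kB(G)\|\le Ce^{-ck}M(G)^{1/4}.$$
In particular, $\|B-S_kB\|_8\le Ce^{-ck}\big(1+\sum_jR^j\|B^{=j}\|_2\big)^{1/4}$.

*Proof.* The function $z\mapsto\log\|T_zB(G)\|$ is subharmonic. It is at most $0$ on $[0,1]$ and at most $\log M(G)$ on $|z|=R$.

Consider the harmonic function on the slit disc with boundary values $0$ on $[0,1]$ and $1$ on the circle. It is continuous up to the slit, so it is at most $1/4$ on some convex open neighbourhood $\mathcal D$ of $[0,1]$. By the maximum principle, $\|T_zB(G)\|\le M(G)^{1/4}$ on $\mathcal D$.

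Let $\psi$ map the unit disc conformally onto $\mathcal D$ with $\psi(0)=0$, and let $\psi(w_0)=1$. Expand $T_{\psi(w)}B=\sum_jw^jB_j$. Each $B_j$ is a fixed linear combination of $B^{=0},\dots,B^{=j}$. Cauchy's estimate gives $\|B_j(G)\|\le M(G)^{1/4}$. Take $S_kB=\mathrm{Re}\sum_{j\le k}w_0^jB_j$. $\square$

**Proof of Theorem 1.** We first rescale, in the spirit of [BDP]. Restrict to the span of the ranges of the matrices $Q(x)$. Choose a distribution on $X$ maximizing $\det\mathbb E_xQ(x)$, and change basis so that $\mathbb E_xQ(x)=I$. First-order optimality gives $\operatorname{tr}Q(x)\le N$ for every $x$. Averaging the certificate
$$s(G)-f(G,x)=\langle P(G),Q(x)\rangle\tag{1}$$
over $x$ gives $\operatorname{tr}P(G)\le2$. (This argument also shows, by compactness, that the minimum defining $\mathrm{sdp}$ is attained.)

For bounded $k$ take $\Psi=1$. Otherwise put $k'=\lfloor k/4\rfloor$. Let $U$ approximate $T_\rho P$ as in Theorem 7 with parameter $k'$, and let $S=S_{k'}$ come from Lemma 8 with $R=\rho^{-1/2}$.

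By that lemma, $\|ST_\rho P-T_\rho P\|_4$ and $\|ST_\rho s-T_\rho s\|_2$ are at most $Ce^{-ck}$. Also, $T_zT_\rho f(G,x)$ is a polynomial in $z$ of degree at most $r$, bounded by 1 on $[0,1]$. It is therefore $O(1)$ on $|z|\le R$, so $|ST_\rho f-T_\rho f|\le Ce^{-ck}$ pointwise.

Put $E=ST_\rho P-U$. It has degree at most $2k'$. We have $\|E\|_4\le\delta'$, where $\delta'$ has the form of the bound in Theorem 7. Apply $ST_\rho$ to (1):
$$ST_\rho s-ST_\rho f=\langle U+E,Q(x)\rangle\ge-N\|E\|.$$
Hence $T_\rho f(G,x)\le\Psi(G)$ for all $G$ and $x$, where
$$\Psi=ST_\rho s+Ce^{-ck}+N\big(\delta'+\|E\|^2/\delta'\big).$$
This function has degree at most $4k'\le k$, and $\|\Psi-T_\rho s\|_2\le2Ce^{-ck}+2N\delta'$. $\square$

## 3. Proof of Theorem 7(a)

Write $\rho=e^{-\eta}$ and $H_s=T_{e^{-s}}$. We use only that $0\preceq P\preceq I$. For a parameter $L=2^t$ and $0\le i\le t$, put
$$s_i=\frac{\eta2^i}{2L},\qquad n_i=8i^22^i,\qquad w_0=\frac14,\qquad w_i=e^{-4\cdot2^i}\quad(i\ge1).$$

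**One round.** Give each coordinate an independent rate-one exponential clock. Let $I_i$ be the set of coordinates whose clocks ring by time $s_i$. Let $\mathsf E_I$ integrate out the coordinates in $I$, so that $H_{s_i}=\mathbb E_{\rm clocks}\mathsf E_{I_i}$.

Let $F=P^{1/2}$. Let $\iota(S)$ be the least $i$ with $|S\cap I_i|>n_i$, or $\infty$ if there is none. Put $F^{(i)}=\sum_{\iota(S)=i}F_S$, and define the PSD functions
$$R_i=\mathbb E_{\rm clocks}\mathsf E_{I_i}\big[F^{(i)}F^{(i)\top}\big],\qquad V=\mathbb E_{\rm clocks}\mathsf E_{I_t}\big[F^{(\infty)}F^{(\infty)\top}\big].$$

If $\iota(S)\ne\iota(S')$, then $S\cap I_t\ne S'\cap I_t$, and so $\mathsf E_{I_t}[F_SF_{S'}^\top]=0$. Moreover, $F^{(i)}$ depends on the clocks only through $I_0,\dots,I_i$. Since the clocks are memoryless,
$$H_{\eta/2}P=V+\sum_{i=0}^tH_{\eta/2-s_i}R_i.\tag{2}$$

**The remainders satisfy $R_i\preceq w_iI$.** The matrix $R_0$ is an average of conditional variances of $F$. As $(F-I/2)^2\preceq I/4$, it is at most $I/4$.

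For $i\ge1$, condition on $I_i$. For $A\subseteq I_i$ let $F_{[A]}=\sum_{S\cap I_i=A}F_S$. The PSD matrices $\mathsf E_{I_i}[F_{[A]}F_{[A]}^\top]$ sum to $\mathsf E_{I_i}P\preceq I$. Each enters $R_i$ with coefficient $\Pr[\iota(A)=i\mid I_i]$.

This coefficient vanishes unless $|A|>n_i$, in which case $n_{i-1}\le|A|(\frac12-\frac1{2i})$. Each element of $A$ lies in $I_{i-1}$ independently with probability at least $1/2$. Hoeffding's inequality bounds the coefficient by $e^{-|A|/(2i^2)}\le w_i$.

**The main term is nearly of low degree.** Write $V=BB^\top$, where $B$ has one block of columns for each outcome of the sets $I_i$ and of the resampled coordinates. That block is $F^{(\infty)}$ times the square root of the outcome's probability. By (2), $\|B(G)\|^2\le N$.

A set $S$ contributes to $B^{=j}$ only if $|S|\ge j$ and $|S\cap I_t|\le n_t$. With $q=1-e^{-\eta/2}$, this gives
$$\|B^{=j}\|_2^2\le N\Pr[\mathrm{Bin}(j,q)\le n_t]\le N2^{n_t}(1-q/2)^j .$$
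Lemma 8, with $R^2(1-q/2)<1$, yields $B'$ of degree at most $k$ with $\|B-B'\|_8\le C\sqrt N\,2^{n_t}e^{-ck}$.

Choose $L$ to be the largest power of two with $n_t\le ck/2$. Then $L=\Omega(k/\log^2k)$ and
$$\|V-B'B'^\top\|_4\le CNe^{-ck/2}.\tag{3}$$

**Recursion.** We maintain terms $wH_{\eta-u}P'$ with $0\preceq P'\preceq I$, starting from $w=1$, $u=0$, $P'=P$. If $u>\eta/2$, discard the term. Otherwise apply (2) to $P'$ and replace the term by
$$wH_{\eta/2-u}V+\sum_i ww_i\,H_{\eta-u-s_i}(R_i/w_i).$$
Keep the first summand and recurse on the others. The process ends because $u$ grows by at least $s_0$ each time.

Give a term the potential $we^{2Lu/\eta}$. The total potential of its children is this times $\sum_iw_ie^{2^i}<3/4$. So the discarded terms have total weight at most $e^{-L}$, and the expanded terms have total weight at most 4.

Replace each kept $V$ by its approximation (3), and let $U$ be the resulting sum. Each $H_s$ preserves degree and positivity and contracts $L^4$. The total error is at most $\sqrt Ne^{-L}+4CNe^{-ck/2}$. $\square$

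## 4. Proof of Theorem 7(b)

We first treat very strong noise, using a Schatten norm as a potential. We then build arbitrarily weak noise from many weak observations.

Call a pair $(G,Y)$ *$\beta$-weak* if $\big|\Pr[Y=y\mid G=g]/\Pr[Y=y]-1\big|\le\beta$ for all $g,y$.

### 4.1 One coordinate

**Lemma 9.** Let $1<p\le2$, $\lambda\ge1$ and $8\lambda^4\beta^2\le p-1$. Let $(G,Y)$ be $\beta$-weak and $P(Y)\succeq0$. Put $b(g)=\mathbb E[P\mid G=g]^{1/2}$, $b_0=\mathbb Eb$ and $V=\mathbb E(b-b_0)^2$. Then
$$\operatorname{tr}(b_0^2+\lambda^2V)^p\le\mathbb E\operatorname{tr}P^p.$$

*Proof.* By continuity assume $P\succ0$. Put $A=\mathbb EP=b_0^2+V$ and $\Gamma=\mathbb E\operatorname{tr}P^p-\operatorname{tr}A^p$.

For $A_1,A_2\succ0$, let $\mathcal L$ be the operator $H\mapsto A_1H+HA_2$, and define $\mathcal E_{A_1,A_2}(H)=\langle H,\mathcal L^{p-2}H\rangle$. The function $t^{p-1}$ is operator increasing and $t^{p-2}$ is operator decreasing [Bha]. So $\mathcal E$ decreases in $A_1$ and $A_2$.

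Fix $g$ and put $H=(b(g)^2-A)/\beta$. Then $H=\mathbb E[w(Y)P]$ for some $w$ with $|w|\le1$ and $\mathbb Ew=0$. Thus $A\pm H$ are averages of $P$. In particular $-A\preceq H\preceq A$, and convexity gives
$$\operatorname{tr}(A+H)^p+\operatorname{tr}(A-H)^p\le2\,\mathbb E\operatorname{tr}P^p.$$
For $|t|<1$, work in an eigenbasis of $A+tH$, with eigenvalues $\mu_i$. The standard second-derivative formula and $A+tH\preceq2A$ give
$$\frac{d^2}{dt^2}\operatorname{tr}(A+tH)^p=p\sum_{i,j}H_{ij}^2\frac{\mu_i^{p-1}-\mu_j^{p-1}}{\mu_i-\mu_j}\ge p(p-1)\mathcal E_{A+tH,A+tH}(H)\ge\frac{p(p-1)}2\mathcal E_{A,A}(H).$$
Consequently
$$\Gamma\ge\tfrac14p(p-1)\,\mathcal E_{A,A}(H).\tag{4}$$

The matrix $Z=b(g)-A^{1/2}$ satisfies $b(g)Z+ZA^{1/2}=\beta H$. Index rows by an eigenbasis of $b(g)$, with eigenvalues $u_i$. Index columns by an eigenbasis of $A^{1/2}$, with eigenvalues $v_j$. Since $b(g)^2\succeq A/2$,
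$$\operatorname{tr}(A^{p-1}Z^2)=\beta^2\sum_{i,j}\frac{H_{ij}^2\,v_j^{2p-2}}{(u_i+v_j)^2}\le\beta^2\mathcal E_{b(g)^2,A}(H)\le2\beta^2\mathcal E_{A,A}(H).$$
Combine this with (4), average over $g$, and use $V\preceq\mathbb EZ^2$. We get $\operatorname{tr}(A^{p-1}V)\le8\beta^2\Gamma/(p(p-1))$.

Finally, $A'=b_0^2+\lambda^2V$ satisfies $A'\preceq\lambda^2A$. By convexity and operator monotonicity,
$$\operatorname{tr}A'^p-\operatorname{tr}A^p\le p\lambda^2\operatorname{tr}(A'^{\,p-1}V)\le p\lambda^4\operatorname{tr}(A^{p-1}V)\le\Gamma.\qquad\square$$

### 4.2 Many coordinates

Suppose each $G_i$ takes every value in its alphabet $\Omega$ with probability at least $\mu$. Let $(\varphi_a)$ be a product orthonormal basis, with $\varphi_0=1$ in each coordinate. Let $|a|$ count the nonconstant factors. For $0<\alpha\le1$ put
$$\ell(\alpha)=6+\log\frac1{\alpha\mu},\qquad h(\alpha)=\alpha\,\ell(\alpha)\,m.$$
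In one coordinate, the squares of the basis functions sum to at most $1/\mu$. Hence
$$\sum_{|a|\le\alpha m}\varphi_a(G)^2\le\sum_{j\le\alpha m}\binom mj\mu^{-j}\le e^{h(\alpha)}.\tag{5}$$
So there are at most $e^{h(\alpha)}$ such indices $a$. Also, every $B$ of degree at most $\alpha m$ satisfies $\|B(G)\|^2\le e^{h(\alpha)}\|B\|_2^2$.

**Lemma 10.** There is $c_\mu>0$ with the following property. Let $(G_i,Y_i)$ be independent $\beta$-weak pairs with $\beta^2\le c_\mu/\ell(\alpha)$. Let $P(Y)$ be an $N\times N$ PSD matrix of trace at most 1. Then some $B$ of degree at most $\alpha m$ satisfies
$$\|B\|_2\le1,\qquad \big\|\mathbb E[P\mid G]-BB^\top\big\|_4\le5Ne^{-\alpha m}.$$

*Proof.* Put $\ell=\ell(\alpha)$, $p=1+1/\ell$, $\lambda=25/\sqrt\mu$ and $c_\mu=1/(8\lambda^4)$. We claim that for any PSD function $P(Y)$, of any dimension, there is a PSD block matrix $\Sigma$ with
$$\operatorname{tr}\Sigma^p\le\mathbb E\operatorname{tr}P^p,\qquad\mathbb E[P\mid G]=\sum_{a,a'}\lambda^{-|a|-|a'|}\varphi_a(G)\varphi_{a'}(G)\,\Sigma_{aa'}.$$

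Use induction on $m$. Fix $Y_2,\dots,Y_m$ and apply Lemma 9 to the first coordinate. Expand $b=\sum_ab_a\varphi_a$, and stack $b_0,\lambda b_1,\lambda b_2,\dots$ vertically into a matrix $\mathbf b$. The matrix $P'=\mathbf b\mathbf b^\top$ has the same nonzero eigenvalues as $\mathbf b^\top\mathbf b=b_0^2+\lambda^2V$. So $\operatorname{tr}P'^p\le\mathbb E_{Y_1}\operatorname{tr}P^p$. Applying the induction hypothesis to $P'(Y_2,\dots,Y_m)$ proves the claim.

Let $\tilde B=\sum_a\lambda^{-|a|}\varphi_a\cdot(\text{row block $a$ of }\Sigma^{1/2})$. Then $\tilde B\tilde B^\top=\mathbb E[P\mid G]$, so $\|\tilde B(G)\|\le1$.

For $j>\alpha m$, at most $N\binom mj\mu^{-j}\le Ne^{\ell j}$ rows of $\Sigma$ have $|a|=j$. By Hölder's inequality their diagonal entries sum to at most $(Ne^{\ell j})^{1-1/p}\le Ne^j$.

Hypercontractivity [O'D, Ch. 10] gives $\|F^{=j}\|_8\le(3/\sqrt\mu)^j\|F^{=j}\|_2$, and this extends to matrix functions by Minkowski's inequality. Therefore $\|\tilde B^{=j}\|_8\le\sqrt N\,5^{-j}$ for $j>\alpha m$.

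Take $B=\tilde B^{\le\alpha m}$. Then $\theta:=\|\tilde B-B\|_8\le\frac54\sqrt N\,5^{-\alpha m}$, and the error is at most $2\theta+\theta^2\le5Ne^{-\alpha m}$. $\square$

### 4.3 Arbitrarily weak noise

Assume $\alpha\le 1$. Let $G'$ be a $\sqrt\rho$-correlated copy of $G$, and put $\mu=(1-\sqrt\rho)\min_g\nu_1(g)$. Define
$$\alpha_1=\alpha/2,\qquad\ell_t=\ell(\alpha_t),\qquad h_t=h(\alpha_t),\qquad\alpha_{t+1}=\alpha_t/(40\ell_t).$$
Then $\ell_{t+1}=\ell_t+\log(40\ell_t)\le2\ell_t$, so
$$h_{t+1}\le\alpha_tm/20\le h_t/2.\tag{6}$$
The same recurrence gives $\ell_t=O(t\log t)$. Hence $\sum_t1/\ell_t=\infty$, which is what makes the construction possible.

**Observations.** In round $t$, independently for each $i$, let $Y_{t,i}$ equal $G'_i$ with probability $\gamma_t=c_0/\sqrt{\ell_t}$, and be uniform on $\Omega$ otherwise. Let $\mathcal F_t$ denote the observations of rounds $1,\dots,t$.

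Given $\mathcal F_{t-1}$, the pairs $(G_i,Y_{t,i})$ are independent, and each value of $G_i$ has probability at least $\mu$. With or without conditioning on $G_i$, each value of $Y_{t,i}$ has probability between $(1-\gamma_t)/|\Omega|$ and $(1-\gamma_t)/|\Omega|+\gamma_t$. So the pairs are $2|\Omega|\gamma_t$-weak. For small $c_0$, Lemma 10 applies to them with parameter $\alpha_t$.

Given $G'_i$, the statistic
$$\sum_{t\le t_*}\gamma_t\Big(\mathbf 1[Y_{t,i}=g]-\frac{1-\gamma_t}{|\Omega|}\Big)\Big/\sum_{t\le t_*}\gamma_t^2$$
has mean $\mathbf 1[G'_i=g]$ and variance at most $1/\sum_{t\le t_*}\gamma_t^2$. This variance tends to 0 as $t_*\to\infty$. So some estimator of $G'_i$ has a transition matrix $K$ tending to the identity.

The one-coordinate matrix of $T_{\sqrt\rho}$ has positive entries. Hence $K^{-1}T_{\sqrt\rho}$ is stochastic for some constant $t_*$. Passing the estimates through this matrix produces a $\sqrt\rho$-correlated copy $\tilde G$ of $G'$. Thus $V_{t_*}=\mathbb E[P(\tilde G)\mid\mathcal F_{t_*}]$ satisfies $\mathbb E[V_{t_*}\mid G]=T_\rho P(G)$.

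**Removing the observations.** For $t=t_*,\dots,0$ we construct $V_t=B_tB_t^\top$, a function of $G$ and $\mathcal F_t$, such that

* $B_t$ has degree at most $2\alpha_{t+1}m$ in $G$;
* $\operatorname{tr}V_t\le e^{4h_{t+1}}$ everywhere.

Both conditions hold at $t=t_*$.

Given $V_t$, expand $B_t=\Phi(G)\mathbf B(\mathcal F_t)$. Here $\Phi$ is the row of blocks $\varphi_aI_N$ with $|a|\le2\alpha_{t+1}m$, in the basis for $\nu$. By (5), $\|\Phi\|_{\rm op}^2\le e^{2h_{t+1}}$, and $\mathbf B$ has at most $Ne^{2h_{t+1}}$ rows. By Parseval, $e^{-4h_{t+1}}\mathbf B\mathbf B^\top$ has trace at most 1.

Apply Lemma 10 to this last matrix, conditionally on $\mathcal F_{t-1}$, to obtain $B$. Set $B_{t-1}=e^{2h_{t+1}}\Phi B$. Its degree is at most $(2\alpha_{t+1}+\alpha_t)m\le2\alpha_tm$. By (5) and (6),
$$\operatorname{tr}V_{t-1}\le e^{6h_{t+1}+h_t}\le e^{4h_t},$$
$$\big\|\mathbb E[V_t\mid G,\mathcal F_{t-1}]-V_{t-1}\big\|_4\le5Ne^{8h_{t+1}-\alpha_tm}\le5Ne^{-\alpha_tm/2}.$$

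Take conditional expectations given $G$ and sum over $t$. This gives $\|T_\rho P-V_0\|_4\le5t_*Ne^{-\alpha_{t_*}m/2}$. The function $U=V_0$ is PSD and has degree at most $2\alpha m$. $\square$

This completes the proof of Theorem 1.

## 5. Independent samples

Theorem 1(b) needs a fixed alphabet. We obtain one by viewing the instance as a random subsample of a larger pool.

Let $x,x'\in\{\pm1\}^n$ be independent and uniform, and put $u=\langle x,x'\rangle/n$. Samples $z$ have law $\zeta$. Planted samples have density $L_x$ with respect to $\zeta$. Put $R(x,x')=\mathbb E_\zeta[L_xL_{x'}]-1$.

**Lemma 11.** Let $m=\Theta(n)$, $L_x\le C_0$ and $\mathrm{cost}(x,z)\ge0$. Suppose that for constants $\tau,\gamma,u_0\in(0,1)$:

1. $\mathbb E_\zeta\,\mathrm{cost}(x,z)\le1$ and $\mathbb E_\zeta[L_x\,\mathrm{cost}(x,z)]\le\tau$ for all $x$;
2. $m|R(x,x')|\le(1-\gamma)nu^2/2$ whenever $|u|\le u_0$;
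3. for every constant $K$, whp $\max_x\sum_{i\le Km}\mathrm{cost}(x,z_i)=O(m)$.

Then there are constants $K,c>0$ with the following property. Take any SDP of size at most $e^{cn}$ that certifies $-\mathrm{cost}(\cdot,z)\le0$ for all $z$, and draw $\mathrm{Bin}(Km,1/K)$ samples from $\zeta$. For large $n$, with probability at least $c$,
$$\mathrm{sdp}\Big(-\frac1m\sum_i\mathrm{cost}(\cdot,z_i)\Big)\ge-21\tau.$$

*Proof.* Choose an integer $K>C_0$ with $(1-\gamma)K/(K-1)\le1-\gamma/2$. Draw a pool $z_1,\dots,z_{Km}$ from $\zeta$. Let the bit $G_i$ indicate whether $z_i$ is kept. Under $\nu$ it is kept with probability $1/K$. Under $\pi$ we draw $x$ and keep it with probability $L_x(z_i)/K$. Given the pool,
$$A_k^2=\mathbb E_{x,x'}\sum_{|S|\le k}\prod_{i\in S}\frac{(L_x(z_i)-1)(L_{x'}(z_i)-1)}{K-1}.$$
Averaging over the pool gives $\mathbb EA_k^2\le\mathbb E_{x,x'}\sum_{j\le k}Z^j/j!$, where $Z=Km|R|/(K-1)=O(n)$.

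Let $k=\alpha n$. The pairs with $|u|\le u_0$ contribute at most $\mathbb Ee^{(1-\gamma/2)nu^2/2}\le\sqrt{2/\gamma}$. The other pairs contribute at most $2e^{-u_0^2n/2}(C/\alpha)^{\alpha n}$, which is $o(1)$ for small $\alpha$.

Let $f(G,x)=-\frac1m\sum_iG_i\,\mathrm{cost}(x,z_i)$ and $\rho=1-\tau$. The planted expectation of $-T_\rho f$ is nonnegative, and its mean over the pool is at most $2\tau$.

By Markov's inequality and assumption 3, with probability at least $1/2$ the pool satisfies $A_k=O(1)$, $|f|=O(1)$ and $\mathbb E_\pi T_\rho f\ge-20\tau$. For each such pool, rescale $f$ and apply Corollary 2 with Theorem 1(b). $\square$

**Proof of Theorem 5.** Let the cost be the indicator that a constraint is violated. Plant by giving the values of its literals the $t$-wise uniform distribution. The planted cost is zero and $L_x=O(1)$.

Let $c_S$ be the expectation of the parity on $S$ under that distribution. Then $R=\sum_{S\ne\emptyset}c_S^2u^{|S|}=O(|u|^{t+1})$.

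For (a), Lemma 11 applies with any $\tau$. Changing one constraint changes the SDP value by $O(1/m)$. So the binomial number of constraints can be replaced by $m$, and McDiarmid's inequality turns constant probability into high probability.

For (b), take the constraints themselves as the coordinates. Since $\mathbb E|u|^s\le(s/n)^{s/2}$ for $s\ge2$,
$$A_k^2\le\sum_{j\le k}\frac{m^j\,\mathbb E|R|^j}{j!}\le1+\sum_{1\le j\le k}\Big(\frac{Cm}j\Big(\frac jn\Big)^{(t+1)/2}\Big)^j\le2$$
for $k=c'n(n/m)^{2/(t-1)}$. Apply Corollary 2 with Theorem 1(a), and then McDiarmid's inequality. $\square$

**Proof of Theorem 4.** We use the reduction of [BKW]. By the semicircle law, choose $\theta>0$ so that whp the top $3\theta n$ eigenvalues of $W$ exceed $2-\varepsilon$. Whp all its eigenvalues exceed $-3$.

Take $m=\lfloor(1-2\theta)n\rfloor$, $\zeta=N(0,I_n)$ and $\mathrm{cost}(x,z)=\langle z,x\rangle^2/n$. Plant by reducing the variance in direction $x$ to $\tau$. Then $L_x\le\tau^{-1/2}$, and
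$$0\le R=\big(1-(1-\tau)^2u^2\big)^{-1/2}-1\le u^2/2+O(u^4)$$
for small $u$. Assumption 3 is the standard norm bound for Gaussian matrices. By Lemma 11, the function $g=-\frac1m\sum_i\mathrm{cost}(\cdot,z_i)$ has $\mathrm{sdp}(g)\ge-21\tau$ with constant probability.

Let $m'$ be the number of samples and $\Pi$ the projector onto their span. By rotation invariance, we may couple $W$ so that this span is the span of its bottom $m'$ eigenvectors.

Whp $(1-3\theta)n\le m'\le(1-\theta)n$, and then $W\succeq(2-\varepsilon)I-5\Pi$. The least singular value of the sample matrix is whp at least $\sqrt n-\sqrt{m'}-o(\sqrt n)$. So $\sum_iz_iz_i^\top\succeq(\theta^2n/5)\Pi$.

It follows that on the cube, $x^\top Wx/n-(2-\varepsilon)-25\theta^{-2}g(x)$ is a PSD quadratic form. Hence
$$\mathrm{sdp}(x^\top Wx/n)\ge2-\varepsilon+25\theta^{-2}\,\mathrm{sdp}(g).$$
For small $\tau$, this is at least $2-2\varepsilon$ with constant probability.

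The left side is 1-Lipschitz in the operator norm of $W$, because the SDP contains degree-2 SoS. By Gaussian concentration it is at least $2-3\varepsilon$ whp. $\square$

## 6. Random regular graphs: proof of Theorem 3

Rescale so that $0\le\phi\le1$. We work in the configuration model, which is simple with probability bounded below.

A switching of two edges changes the SDP value by $O(1/n)$. The value is therefore concentrated around its mean [Wor, Theorem 2.19]. So it suffices to prove the bound with constant probability.

**Product structure.** Fix a large even constant $b$. Group $dn$ slots into $m=\lfloor dn/b\rfloor$ blocks of size $b$, and pair the $O(1)$ leftover slots in a fixed way.

The *base* is a uniformly random bijection from half-edges to slots. The coordinate $G_i$ is a uniformly random perfect matching of block $i$. Together these generate the configuration model. Given the base, the objective has degree one in $G$, over a fixed alphabet.

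**Planting.** Give each vertex an independent colour $a\sim\sigma$. Give its half-edges *types* by arranging, in uniformly random order, $D_{aa'}$ copies of $(a,a')$ for each $a'$. One type has law $\omega(a,a')=\sigma_aD_{aa'}/d$. This law is invariant under the reversal $J:(a,a')\mapsto(a',a)$.

In each block, with probability $\varepsilon$ choose a uniform matching. Otherwise choose uniformly among the matchings with the most pairs of mutually reversed types. The planted solution applies an optimal $\chi$ to the colours.

If the types in a block are independent, the law of large numbers shows that a best matching reverses all but $o(b)$ pairs in expectation. Whp all but $o(n)$ blocks contain half-edges of distinct vertices, and so have independent types. For large $b$ and $\rho=1-\varepsilon$, the planted expectation of $T_\rho f$ is then at least $\mathrm{opt}_\phi(D)-4\varepsilon$.

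By Corollary 2, it remains to show that for some $\alpha>0$, we have $A_{\alpha n}=O(1)$ with constant probability over the base.

**One block.** Let $L(\tau,G_i)$ be the density of the matching given the types $\tau$. For a set $S$ of slots in the block, let $L_S$ be $L-1$ averaged over independent types outside $S$.

The rule is invariant under permutations of the slots, and $L$ has mean 1 over matchings. The stabilizer of one slot acts transitively on matchings, so $L_S=0$ when $|S|\le1$. The stabilizer of two slots has two orbits, so
$$L_{\{h,h'\}}=g(\tau_h,\tau_{h'})\,\xi(G_i),\qquad\xi=\begin{cases}1&h,h'\text{ matched},\\-1/(b-2)&\text{otherwise.}\end{cases}$$
Here $\mathbb E\xi^2=1/(b-2)$, and $1+g$ is the density of the types of a matched pair with respect to $\omega\otimes\omega$.

As an operator on $L^2(\omega)$, $g$ kills constants. On mean-zero functions it tends to $(1-\varepsilon)J$ as $b\to\infty$.

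**One vertex.** Let $\Pi$ be conditional expectation given the first colour of a type. The transition operator between the types of two half-edges at one vertex is $K=(d\Pi-I)/(d-1)$.

Suppose $(d-1)JK\psi=z\psi$, where $\psi\neq0$ has mean zero, and put $v=\Pi\psi$. Then $(I+zJ)\psi=dv$, so $(1-z^2)\psi=d(v-zJv)$.

If $v=0$, then $z^2=1$. Otherwise, applying $\Pi$ gives $zDv=(z^2+d-1)v$. So $z^2-\lambda z+d-1=0$ for some real $\lambda$ with $|\lambda|\le2\sqrt{d-1}$, and hence $|z|=\sqrt{d-1}$.

Thus $JK$ has spectral radius at most $(d-1)^{-1/2}$ on mean-zero functions. Put $\theta=(1-\varepsilon/2)/\sqrt{d-1}$ and $w=\theta^2/(b-2)$. Fix $b$ so large that
$$\|(gK)^t\|\le C\theta^t\ \text{ for all }t,\qquad\kappa:=(b-1)(d-1)w<1.\tag{7}$$
From now on, constants may depend on $b$.

**One Efron–Stein component.** The component of $d\pi/d\nu$ at a set $\mathcal B$ of blocks is $\mathbb E_{\rm types}\prod_{i\in\mathcal B}(L(\tau,G_i)-1)$.

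Call a half-edge in these blocks *live* if another half-edge of the same vertex also lies in these blocks. The other half-edges have independent types, so we average them out. The component then vanishes unless every block of $\mathcal B$ has at least two live half-edges.

In that case, the live half-edges are the edges of a bipartite multigraph between vertices and blocks, with minimum degree at least two. Suppose it has $j$ edges, $s$ nodes of degree at least three, and $y$ components that are cycles.

Fix the types on edges at the $s$ nodes, in at most $C^s$ ways. Each of these nodes contributes a bounded factor. What remains is $O(s)$ paths and $y$ cycles. Apart from the factors $\xi$, each gives an entry or a trace of an alternating product of $g$ and $K$. By (7), one containing $t$ blocks of degree two contributes at most $C\theta^t$. So the squared norm of the component is at most
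$$C^{s+y}\,w^{\#\{\text{blocks of degree two}\}}.\tag{8}$$

For fixed $t_0$, the vertex–block incidence graph of the base has $O(1)$ cycles shorter than $t_0$ in expectation. Restrict to an event of probability $9/10$ on which it has $O(1)$ such cycles. On this event $y\le O(1)+j/t_0$.

**Summing the components.** The set $\mathcal B$ is determined by its $j$ live slots, and $j\le b\alpha n$. The base maps a given set of $j$ half-edges onto a given set of $j$ slots with probability $1/\binom{dn}j$. We sum (8), without the factor $C^y$, over both sets.

Fix $\gamma>0$ and take $\alpha$ small. The total weight of the slot sets is the coefficient of $z^j$ in
$$\Big(1+\tbinom b2wz^2+O(z^3)\Big)^m,$$
a polynomial with nonnegative coefficients. For small $z>0$, this coefficient is at most $z^{-j}\exp\big((1+\gamma)dn(b-1)wz^2/2\big)$. The minimizing $z$ is $O(\sqrt\alpha)$, and gives the bound
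$$\big((1+\gamma)(b-1)w\cdot edn/j\big)^{j/2}.$$
In the same way, using $(1+\binom d2z^2+O(z^3))^n$, the half-edge sets have total weight at most
$$\big((1+\gamma)(d-1)\cdot edn/j\big)^{j/2}.$$
Stirling's formula gives $\binom{dn}j\ge\big((1-\gamma)edn/j\big)^j/(e\sqrt j)$.

So the expectation of $A_{\alpha n}^2$ on our event is at most
$$1+O(1)\sum_{j\ge1}\sqrt j\,\Big(\frac{1+\gamma}{1-\gamma}\,C^{1/t_0}\sqrt\kappa\Big)^j .$$
Since $\kappa<1$, the sum is finite for small $\gamma$ and large $t_0$. Markov's inequality completes the proof. $\square$

## 7. Strong subsampling fails: proof of Theorem 6

**The graph.** Let $t=4(6n-1)(6n-2)(6n-3)$. For each of the $2n$ literals on $n$ variables, create three *clusters* of $t$ vertices. Join all vertices of each literal to all vertices of its negation.

For each ordered 4-tuple of distinct clusters, add a *clause vertex* joined to all $4t$ vertices of those clusters. Each cluster lies in $t$ tuples, so the graph is simple and $4t$-regular. Literal edges make up $3/5$ of all edges, and clause edges make up $2/5$.

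**Upper bound on the full graph.** Let $y$ be a $\pm1$ assignment. Let $\mu$ be its mean over the literal vertices, and $a_i^\pm$ its means over the two literals of variable $i$. The fraction of literal edges cut is
$$\mathbb E_i\frac{1-a_i^+a_i^-}2\le1-\mathbb E_i\Big(\frac{a_i^++a_i^-}2\Big)^2\le1-\mu^2.$$

For signs $y_0,\dots,y_4$,
$$-y_0\sum_{i=1}^4y_i\le\Big|\sum_{i=1}^4y_i\Big|=\frac32+\frac12\sum_{1\le i<j\le4}y_iy_j-\frac12y_1y_2y_3y_4.$$
Apply this to a random clause vertex and one random vertex from each of its clusters. The law of these four vertices is within total variation distance $O(1/n)$ of independent uniform. So the fraction of clause edges cut is at most
$$\frac12+\frac18\Big(\frac32+3\mu^2-\frac{\mu^4}2\Big)+O(1/n)\le\frac{11}{16}+\frac38\mu^2+O(1/n).$$

The total is at most $\frac35+\frac25\cdot\frac{11}{16}+O(1/n)=\frac78+O(1/n)$. Every step uses a square of a polynomial of degree at most two, or a nonnegative function of at most five Boolean variables. Hence this is an SoS proof of degree 10.

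**Lower bound on the subsample.** Each cluster keeps $K/4$ vertices in expectation, with variance at most $K/4$. Whp $(3K/8+o(1))n$ clause vertices are kept. Up to $o(n)$ exceptions, their tuples of literals can be coupled with independent uniform tuples.

View each tuple as a 4-XOR constraint requiring the product of its literals to be $-1$. Let $\mathrm{sat}(x)$ be the fraction of these constraints that $x$ satisfies.

Given $x\in\{\pm1\}^n$, assign each literal vertex the value of its literal. Assign each clause vertex the opposite of the majority of its four literals, breaking ties arbitrarily. Each vertex then depends on at most four variables. So SoS proofs about the cut pull back to proofs about $x$, with at most four times the degree.

Reweight the edges as if every cluster had exactly $K/4$ vertices. This changes the expected SoS value by an amount tending to 0 as $K\to\infty$.

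All literal edges are cut. At each clause vertex at least half the edge weight is cut, and three quarters is cut if the constraint holds. So constant-degree SoS proves that the cut is at least
$$\frac35+\frac25\Big(\frac12+\frac{\mathrm{sat}(x)}4\Big).$$
By Theorem 5(a), or by [Gri, Sch], SoS of linear degree whp gives $\mathrm{sat}$ value at least $1-\varepsilon$. The expected SoS value of the cut is therefore at least $9/10-\varepsilon$ for large $K$. $\square$

## References

* [BBK+] A. Bandeira, J. Banks, D. Kunisky, C. Moore, A. Wein. Spectral planting and the hardness of refuting cuts, colorability, and communities in random graphs. COLT 2021.
* [BDP] J. Briët, D. Dadush, S. Pokutta. On the existence of 0/1 polytopes with high semidefinite extension complexity. Math. Programming, 2015.
* [Bha] R. Bhatia. *Matrix Analysis*. Springer, 1997.
* [BHHS] B. Barak, M. Hardt, T. Holenstein, D. Steurer. Subsampling mathematical relaxations and average-case complexity. arXiv:0911.5526.
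* [BHK+] B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. FOCS 2016.
* [BKW] A. Bandeira, D. Kunisky, A. Wein. Computational hardness of certifying bounds on constrained PCA problems. ITCS 2020.
* [BR] J. Brown-Cohen, P. Raghavendra. Extended formulation lower bounds for refuting random CSPs. arXiv:1911.02911.
* [DMS] A. Dembo, A. Montanari, S. Sen. Extremal cuts of sparse random graphs. Ann. Probab., 2017.
* [Eld] R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. GAFA, 2013.
* [Fri] J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. Mem. AMS, 2008.
* [GJJ+] M. Ghosh, F. Jeronimo, C. Jones, A. Potechin, G. Rajendran. Sum-of-squares lower bounds for Sherrington–Kirkpatrick via planted affine planes. FOCS 2020.
* [Gri] D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. Theoret. Comput. Sci., 2001.
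* [HKK+] J.-T. Hsieh, D. Kane, P. Kothari, J. Li, S. Mohanty, S. Tiegel. Rigorous implications of the low-degree heuristic. arXiv:2601.05850.
* [HKP+] S. Hopkins, P. Kothari, A. Potechin, P. Raghavendra, T. Schramm, D. Steurer. The power of sum-of-squares for detecting hidden structures. FOCS 2017.
* [Hop] S. Hopkins. *Statistical Inference and the Sum of Squares Method*. PhD thesis, Cornell, 2018.
* [KL] P. Kothari, A. Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300.
* [KMOW] P. Kothari, R. Mori, R. O'Donnell, D. Witmer. Sum of squares lower bounds for refuting any CSP. STOC 2017.
* [KPX] P. Kothari, A. Potechin, J. Xu. Sum-of-squares lower bounds for independent set in ultra-sparse random graphs. arXiv:2406.18429.
* [KY] D. Kunisky, X. Yu. Computational hardness of detecting graph lifts and certifying lift-monotone properties of random regular graphs. arXiv:2404.17012.
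* [LRS] J. Lee, P. Raghavendra, D. Steurer. Lower bounds on the size of semidefinite programming relaxations. arXiv:1411.6317.
* [Mao] S. Mao. The polynomial-time low-degree conjecture is false. arXiv:2607.20318.
* [MRX] S. Mohanty, P. Raghavendra, J. Xu. Lifting sum-of-squares lower bounds: degree-2 to degree-4. STOC 2020.
* [OAI] OpenAI. Exponential PSD rank of positively shifted matching matrices. Preprint, github.com/openai/math, 2026.
* [O'D] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge, 2014.
* [Sch] G. Schoenebeck. Linear level Lasserre lower bounds for certain k-CSPs. FOCS 2008.
* [Wor] N. Wormald. Models of random regular graphs. *Surveys in Combinatorics*, 1999.
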